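\documentclass[11pt]{article}

\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{conjecture}{Conjecture}

\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Aut}{Aut}
\newcommand{\En}{\mathcal E}
\newcommand{\E}{\mathbb E}
\newcommand{\wh}{\widehat}
\newcommand{\one}{\mathbf 1}

\title{One-Factorizations of Vertex-Transitive Graphs\\ of Large Degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $G$ be a connected simple vertex-transitive graph of even order and degree $d$. A conjecture going back to Stong states that $G$ has a $1$-factorization whenever it is a Cayley graph. We prove this for every sufficiently large even $d$, and without the Cayley assumption. For large odd $d$ we reach the same conclusion unless $V(G)$ has an invariant partition into odd sets of size at most $2d-3$ such that every vertex has exactly one neighbour outside its own set. For vertex-transitive graphs this exceptional case cannot be omitted. The degree threshold is an absolute constant, and nothing is assumed about the order or the expansion of $G$.
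\end{abstract}

\section{Introduction}

A \emph{$1$-factorization} of a graph is a partition of its edges into perfect matchings. A $d$-regular graph has one exactly when its chromatic index is $d$. Every connected vertex-transitive graph of even order has a perfect matching~\cite[Theorem~3.5.1]{GR}, but the Petersen graph has no $1$-factorization. For Cayley graphs no such example is expected.

\begin{conjecture}[see Stong~\cite{Stong}]\label{conj:stong}
Every connected Cayley graph of even order has a $1$-factorization.
\end{conjecture}

Stong proved this for $2$-groups and for abelian and dihedral groups. Abdollahi~\cite{Abd} proved it for nilpotent groups, and Alspach, Liu, and Zhang~\cite{ALZ} for cubic Cayley graphs of solvable groups.

Results that do not restrict the group come from density or expansion. Csaba, K\"uhn, Lo, Osthus, and Treglown~\cite{CKLOT} showed that a regular graph of large even order $n$ and degree at least $n/2$ has a $1$-factorization. K\"uhn and Osthus~\cite{KO} treated robust expanders of linear degree. Ferber and Jain~\cite{FJ} reached large constant degree $d$, provided that all nontrivial eigenvalues are at most $d^{0.9}$ in absolute value. A general Cayley graph has neither property. It may be very sparse, almost bipartite, or shaped like a long cycle.

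Our main result needs only a large degree and the absence of one explicit configuration.

\begin{theorem}\label{thm:main}
There is an absolute constant $d_0$ with the following property. Let $G$ be a connected simple vertex-transitive graph of even order and degree $d\ge d_0$. Then $G$ has a $1$-factorization, unless $\Aut(G)$ has a block of imprimitivity $B$ such that
\[
 |B|\text{ is odd},\qquad d\le |B|\le 2d-3,\qquad G[B]\text{ is $(d-1)$-regular}.
\]
\end{theorem}

Proposition~\ref{prop:example} gives graphs of arbitrarily large degree that have such a block and no $1$-factorization. The theorem settles Conjecture~\ref{conj:stong} for all large even degrees.

\begin{corollary}\label{cor:main}
A connected vertex-transitive graph $G$ of even order and degree $d\ge d_0$ has a $1$-factorization in each of the following cases.
\begin{enumerate}[label=\textup{(\roman*)},nosep]
\item The degree $d$ is even.
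\item The graph $G$ is triangle-free.
\item The graph $G$ is a Cayley graph, and no subgroup of odd order at most $2d-3$ contains all but one element of the connection set.
\end{enumerate}
\end{corollary}

\begin{proof}
Suppose that $B$ is a block as in Theorem~\ref{thm:main}. Since $|B|$ is odd, $d-1$ is even. Since $d-1>|B|/2$, the graph $G[B]$ has a triangle. In a Cayley graph, the translate of $B$ containing the identity is a subgroup, and it contains $d-1$ elements of the connection set.
\end{proof}

We do not prove the whole conjecture. Small degrees and the family excluded in (iii) remain open, and our proof gives no explicit value of $d_0$.

The method starts from the work of Cao, Lu, and Zhao~\cite{CLZ} on percolated vertex-transitive graphs. They express the obstructions of Tutte and Ore through cuts, near-bipartite colourings, and the bipartite double cover, and deduce that a sparse random subgraph keeps the factors of its host. When the host has a small cut, they pass to a block system and lift a matching from the quotient. We use both ideas. Their union bound over cuts requires degree at least of order $\log n$. We replace it by a discrepancy theorem that controls all cuts with no dependence on $n$.

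The proof then divides according to a smoothed effective resistance in the double cover. If it is small, we remove regular bipartite subgraphs until little remains, and absorb the remainder into the first of them. This outline is familiar for dense and pseudorandom graphs~\cite{PR,FJ,FFMYZ}; here it has to work without expansion. If the resistance is not small, the graph consists of dense blocks joined by a graph of bounded degree. We colour the edges between blocks first and complete the colouring inside each block.

Section~\ref{sec:prelim} contains the factor criteria and the rounding tools. Sections~\ref{sec:diffuse} and~\ref{sec:blocks} treat the two cases. Section~\ref{sec:remarks} discusses the exceptional graphs.

\section{Preliminaries}\label{sec:prelim}

Graphs are finite and simple, while multigraphs may have loops and parallel edges. For a multigraph $F$, let $\partial_FS$ be the set of edges with exactly one end in $S$, and put
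\[
 \En_F(f):=\sum_{xy\in E(F)}(f(x)-f(y))^2 .
\]
Thus $\En_F(\one_S)=|\partial_FS|$ and $\En_F(f)\le2\Delta(F)\|f\|_2^2$. In a bipartite multigraph we give each vertex the sign $s(x)=\pm1$ of its side and write $s(S):=\sum_{x\in S}s(x)$. Let $\partial_F^\pm S$ consist of the edges of $\partial_FS$ whose end in $S$ has sign $\pm$, and put
\[
 \Phi_F(S):=\sum_{x\in S}s(x)\deg_F(x)=|\partial_F^+S|-|\partial_F^-S|.
\]
The \emph{double cover} $\wh F$ has vertices $v^+,v^-$ for $v\in V(F)$. Each edge $uv$ has two \emph{lifts} in it, namely $u^+v^-$ and $v^+u^-$.

We argue along sequences of graphs with $d\to\infty$, and assertions are made for all sufficiently late terms. Asymptotic estimates are uniform over vertices, sets, and functions. The letter $C$ denotes an absolute constant whose value may change.

\subsection{Factor criteria and small cuts}

We use the theorems of Hall, K\H onig, Tutte, and Vizing freely. By the theorem of Nash-Williams and Tutte, a multigraph has $k$ edge-disjoint spanning trees if every partition into $t$ parts has at least $k(t-1)$ crossing edges. A spanning tree has a subgraph with any prescribed degree parities of even sum. A connected vertex-transitive graph of odd order has a perfect matching after any one vertex is deleted~\cite[Theorem~3.5.1]{GR}.

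The first lemma is a form of Ore's factor criterion.

\begin{lemma}\label{lem:ore}
Let $R$ be a bipartite multigraph, let $b:V(R)\to\mathbb Z$, and let $1/4\le\lambda\le3/4$. If
\[
 \Bigl|\sum_{x\in S}s(x)\bigl(b(x)-\lambda\deg_R(x)\bigr)\Bigr|\le\frac{|\partial_RS|}{4}
\]
for all $S$, then $R$ has a subgraph with degree function $b$.
\end{lemma}

\begin{proof}
By the max-flow min-cut theorem, changing each edge weight by at most $1/4$ turns the constant weight $\lambda$ into a weighting with degrees $b$. The incidence matrix is totally unimodular, so there is also a $\{0,1\}$-weighting with these degrees.
\end{proof}

The second lemma reads a Tutte obstruction as a cut of the double cover.

\begin{lemma}\label{lem:tutte}
Let $Q$ be a connected loopless $\Delta$-regular multigraph of even order, with $|\partial_QA|\ge1.1\Delta$ whenever $3\le|A|\le|V(Q)|-3$. Let $p>0$. If a spanning subgraph $J$ satisfies
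\begin{equation}\label{eq:tutte}
 \bigl||\partial^\pm_{\wh J}S|-p|\partial^\pm_{\wh Q}S|\bigr|\le p|\partial_{\wh Q}S|/100
\end{equation}
for all $S$ and both signs, then $J$ has a perfect matching.
\end{lemma}

\begin{proof}
Taking $S=A^+\cup A^-$ gives $|\partial_JA|\ge0.98p|\partial_QA|$, so $J$ is connected. Suppose that $J-U$ has $t\ge|U|+2$ odd components. Then $U\ne\emptyset$. Let $Y$ be the set of isolated vertices of $J-U$, put $S=Y^+\cup U^-$, and write $a=|\partial^+_{\wh Q}S|$ and $b=|\partial^-_{\wh Q}S|$. Then $b-a=\Delta(|U|-|Y|)$. Since $\partial^+_{\wh J}S$ is empty, $a\le(a+b)/100$, and hence $0\le a+b\le(b-a)/0.98$. Therefore
\[
 |\partial^-_{\wh J}S|\le1.04\,p\Delta(|U|-|Y|).
\]
Each of the other $t-|Y|$ odd components sends at least $1.07p\Delta$ edges of $J$ to $U$. Each such edge has a lift in $\partial^-_{\wh J}S$, a contradiction.
\end{proof}

\begin{lemma}[Cao, Lu, and Zhao~{\cite[Lemma~2.7]{CLZ}}]\label{lem:clz}
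Let $G$ be a connected vertex-transitive graph of degree $d\ge4$. If $|\partial_GA|<2d-2$ for some $A$ with $2\le|A|\le|V(G)|-2$, then $\Aut(G)$ has a nontrivial block $B$ such that $d\le|B|\le2d-3$ and $G[B]$ is $(d-1)$-regular.
\end{lemma}

\subsection{Rounding without a union bound}

The next lemma comes from the proof of the Koml\'os conjecture by Guo, Fang, and Lu, as simplified by Karingula and Lovett~\cite[Lemma~1.4]{KL}. It is stated there for finitely supported distributions. We repeat that argument for densities.

\begin{lemma}\label{lem:shift}
Let $\rho$ be a probability density on $\mathbb R^N$ with mean $\mu$. If $\int|\rho(x+6u_i)-\rho(x)|\,dx\le2/3$ for $i=1,\dots,n$, then $\mu+\sum_i\epsilon_iu_i$ lies in the convex hull of $\{\rho>0\}$ for some signs $\epsilon_i$.
\end{lemma}

\begin{proof}
We allow densities on $\mathbb R^N\times\{0,1\}^k$ and use induction on $n$. The case $n=0$ is clear. Let $\rho'(x,0)$ and $\rho'(x,1)$ be half of the larger and half of the smaller of the two values $\rho(x\pm3u_n)$. Then $\rho'$ is a density with mean $(\mu,t)$, where $t\ge1/3$. Sorting two numbers contracts $\ell^1$ distance, so $\rho'$ satisfies the hypothesis for $i<n$.

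By induction, $(\mu+\sum_{i<n}\epsilon_iu_i,t)$ is a convex combination of points where $\rho'>0$. Each point with last coordinate $0$ can be moved into $\{\rho>0\}$ by one of $\pm3u_n$. Together these moves shift the combination by $au_n$, where $|a|\le2$. The other points have weight $t$ and can be moved in both directions, so they can contribute $a'u_n$ for any $|a'|\le1$. Choose $a'$ with $a+a'=\pm1$.
\end{proof}

The following statement combines the Koml\'os bound with the Kadison--Singer bound of Marcus, Spielman, and Srivastava~\cite{MSS}. Akbas and Sra~\cite{AS} have obtained simultaneous signings of this kind from the theorem of Guo, Fang, and Lu and Gaussian determinant estimates. We include a direct proof of the form we need.

\begin{theorem}\label{thm:signing}
Let $v_1,\dots,v_n$ be vectors with $\|v_i\|_2\le1$. Let $A_1,\dots,A_n$ be positive semidefinite matrices with $\sum_iA_i\preceq I$ and $\tr A_i\le\tau$, where $0<\tau\le1$. Then there are signs with
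\[
 \Bigl\|\sum_i\epsilon_iv_i\Bigr\|_\infty\le C
 \qquad\text{and}\qquad
 \Bigl\|\sum_i\epsilon_iA_i\Bigr\|\le C\sqrt\tau .
\]
\end{theorem}

\begin{proof}
Put $\kappa=200$, $\delta=\kappa\sqrt\tau$, and $A(x)=\sum_ix_iA_i$. On the convex set $\{A(x)\prec\delta I\}$ take the density
\[
 \rho(x)\propto e^{-\|x\|_2^2/(2\kappa^2)}\det(\delta I-A(x))^4 .
\]
Write $R=(\delta I-A(x))^{-1}$ and $a_i=\tr(RA_i)\ge0$. Then $\partial_i\rho=-(x_i/\kappa^2+4a_i)\rho$.

Fix a unit vector $w$ and let $g_i=w^TRA_iRw\ge0$. Since $A_iRA_i\preceq a_iA_i$, we have $\partial_ig_i\le2a_ig_i$. The function $\rho g_i$ vanishes to second order on the boundary, so integration by parts gives
\[
 \E[x_ig_i]=\kappa^2\,\E[\partial_ig_i-4a_ig_i]\le0 .
\]
Sum over $i$ and use $RA(x)R=\delta R^2-R$. This gives
\[
 \delta\,\E\|Rw\|_2^2\le\E\,w^TRw\le(\E\|Rw\|_2^2)^{1/2}.
\]
Hence $\E R\preceq I/\delta$ and $\E a_i\le\tau/\delta$.

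Since $\int\partial_i\rho=0$, the mean $\mu$ of $\rho$ satisfies $\mu_i=-4\kappa^2\E a_i\ge-4\kappa\sqrt\tau$. The determinant factor is nonincreasing in $x_i$, so $\E\max\{x_i,0\}$ is at most its Gaussian value, which is below $\kappa/2$. Consequently
\[
 \int|\partial_i\rho|=2\,\E\max\{x_i/\kappa^2+4a_i,\,0\}\le9/\kappa .
\]
For the vectors, take $\rho_0(y)=\prod_k\kappa^{-1}\cos^2(\pi y_k/(2\kappa))$ on the cube $\|y\|_\infty\le\kappa$. By Cauchy--Schwarz, $\int|\partial_v\rho_0|\le(\int(\partial_v\rho_0)^2/\rho_0)^{1/2}=\pi\|v\|_2/\kappa$.

As $6(\pi+18)/\kappa<2/3$, Lemma~\ref{lem:shift} applies to $\rho_0\otimes\rho\otimes\rho$ with $u_i=(v_i,e_i,-e_i)$. It gives $\|\sum_i\epsilon_iv_i\|_\infty\le\kappa$ and $A(\mu\pm\epsilon)\preceq\delta I$. Thus $\pm A(\epsilon)\preceq5\kappa\sqrt\tau I$.
\end{proof}

Fix a multigraph $\Gamma$, and write $\En=\En_\Gamma$ and $\partial=\partial_\Gamma$. We consider functions on $V(\Gamma)$ modulo those that are constant on components, so that $\En$ is positive definite. A \emph{form} is a positive semidefinite quadratic form on this space, and its trace is taken relative to $\En$. For a linear functional $\ell$ put
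\[
 \|\ell\|_*^2:=\sup_f\ell(f)^2/\En(f)=\tr(\ell^2).
\]
Inside $\|\cdot\|_*$ the letter $f$ is the variable. In particular, $\|f(x)-f(y)\|_*^2$ is the \emph{resistance} of the edge $xy$. The resistances of all edges sum to at most $|V(\Gamma)|$.

\begin{lemma}\label{lem:round}
Suppose that all edges of $\Gamma$ have resistance $O(1/d)$. Let $\omega_j$ be finitely many independent variables, each with finitely many values. Let a vector $v_j$, forms $A_{j,i}$, and functionals $\ell_{j,i}$ be determined by $\omega_j$, and suppose that always
\[
 \|v_j\|_2^2\le\tau_1,\qquad \sum_i\tr A_{j,i}\le\tau_2,\qquad \sum_i\|\ell_{j,i}\|_*^2\le\tau_3 .
\]
Let $v,A_i,\ell_i$ be the sums over $j$. For $0<\epsilon\le1$ there is an outcome such that, for all $i,f,S$,
\begin{align*}
 \|v-\E v\|_\infty&=O(\sqrt{\tau_1}),\\
 |A_i(f)-\E A_i(f)|&\le\epsilon\,\E A_i(f)+O(\tau_2/\epsilon)\En(f),\\
 |\ell_i(\one_S)-\E\ell_i(\one_S)|&=O(\sqrt{\tau_3/d})\,|\partial S| .
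\end{align*}
\end{lemma}

\begin{proof}
We first extend Theorem~\ref{thm:signing} to general variables by the halving method of~\cite{LSV}. Suppose that the vectors have norm at most $1$, and that the matrices have trace at most $\tau\le1$ and expected sum at most $I$. By approximation, each variable is uniform on a list of length $2^t$. Pair the entries of each list and keep one entry of each pair. To choose it, apply Theorem~\ref{thm:signing} to the differences of the paired vectors and the direct sums of the paired matrices. At list length $2^k$, this moves the mean vector by at most $C2^{-k}$. It moves the mean matrix $M$ by at most $C2^{-k/2}\sqrt\tau\max\{1,\|M\|\}$. Summing over $k$, the total errors are at most $C$ and $C\sqrt\tau$.

Now write $A_{j,i}$ as a matrix relative to $\E A_i+(C^2\tau_2/\epsilon^2)\En$, and take the direct sum over $i$. The traces are at most $\epsilon^2/C^2$, which proves the first two estimates.

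Apply the second estimate to independent edge sampling, as in~\cite{HO}. We obtain $\Gamma'\subseteq\Gamma$ with $p\En/2\le\En_{\Gamma'}\le2p\En$, where $p=\Theta(1/d)$. Every functional can be written as $\ell(f)=\sum_{xy\in\Gamma'}\varphi_{xy}(f(x)-f(y))$ with $\|\varphi\|_2^2\le2\|\ell\|_*^2/p$. Append the suitably scaled coefficient vectors of the $\ell_{j,i}$ to $v_j$. Each coefficient then has error $O(\sqrt{\tau_3/p})$, and at most $2p|\partial S|$ of them contribute to $\ell_i(\one_S)$.
\end{proof}

By rescaling, boundedly many families with different parameters $\tau$ can be treated at once, each with its own error bound. We call a random rule \emph{local} if the fate of each edge depends on $O(1)$ independent variables and each variable affects $O(1)$ edges.

\begin{corollary}\label{cor:sample}
Let $\Gamma$ be bipartite with all resistances $O(1/d)$. Let $F_1,\dots,F_N$ be edge-disjoint subgraphs produced by a local rule, and let $0<\epsilon\le1$. Some outcome satisfies, for all $i,f,S$,
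\begin{align*}
 |\En_{F_i}(f)-\E\En_{F_i}(f)|&\le\epsilon\,\E\En_{F_i}(f)+O(1/(\epsilon d))\En(f),\\
 |\Phi_{F_i}(S)-\E\Phi_{F_i}(S)|&=O(1/d)|\partial S| .
\end{align*}
\end{corollary}

\begin{proof}
Split the variables into $O(1)$ classes so that no edge depends on two variables of one class, and fix the classes in turn. At each step, the conditional expectations are sums of terms that involve at most one current variable. Apply Lemma~\ref{lem:round} with $\tau_2,\tau_3=O(1/d)$ and with $\epsilon$ divided by a constant.
\end{proof}

\subsection{Smoothing}

Let $\Gamma$ be a connected $d$-regular bipartite graph, and let $Pf(x)$ be the mean of $f$ over the neighbours of $x$. The spectrum of $P$ lies in $[-1,1]$, and $\En(f)=d\langle f,(I-P)f\rangle$. Together with Jensen's inequality, this gives
\begin{equation}\label{eq:smooth}
 \En(Pf)\le\En(f),\qquad d\|f-Pf\|_2^2\le2\En(f),\qquad \|f(x)-Pf(x)\|_*^2\le1/d .
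\end{equation}
Hence every subgraph $F$ satisfies
\begin{equation}\label{eq:rough}
 \En_F(f)\le2\En_F(Pf)+8\Delta(F)\En(f)/d .
\end{equation}
For an edge $xy$ put $r(xy):=\|Pf(x)-Pf(y)\|_*^2$.

\begin{definition}
A sequence of connected $d$-regular bipartite graphs is \emph{diffuse} if
\[
 \max_er(e)=o(1/d)\qquad\text{and}\qquad\max_x\sum_{e\ni x}r(e)=O(1/d).
\]
\end{definition}

We always have $\sum_er(e)\le\tr P^2=|V(\Gamma)|/d$. Thus the second condition is automatic for vertex-transitive graphs. If the second largest eigenvalue of $P$ is bounded away from $1$, we say that $\Gamma$ has a \emph{gap}. In that case $r(e)=O(1/d^2)$, so $\Gamma$ is diffuse.

In a diffuse graph all resistances are at most $5/d$, by \eqref{eq:smooth}. Moreover,
\begin{equation}\label{eq:star}
 \Bigl\|\sum_{y\sim x}c_y\bigl(f(y)-Pf(x)\bigr)\Bigr\|_*=O(1)\qquad\text{whenever all }|c_y|\le1 .
\end{equation}
To see this, write each difference as $(f(y)-Pf(y))+(Pf(y)-Pf(x))$ and apply Cauchy--Schwarz to the two sums.

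\section{One-factorizations of diffuse graphs}\label{sec:diffuse}

This section proves the following theorem, which does not use symmetry.

\begin{theorem}\label{thm:diffuse}
Let $G$ run through a sequence of $d$-regular graphs of even order whose double covers are connected and diffuse. Then eventually $G$ has a $1$-factorization.
\end{theorem}

Throughout the section, $\Gamma=\wh G$.

\subsection{Pairs and batches}

We first check that $|\partial_GA|\ge2d$ whenever $3\le|A|\le|V(G)|/2$. For $|A|\le d/2$ this follows from simplicity. Suppose that it fails for a larger $A$, and let $f$ be the indicator of $A^+\cup A^-$. Then $\En(f)<4d$, so $Pf$ changes by $o(1)$ along each edge. Also $\|f-Pf\|_1=2\En(f)/d<8$. Thus $Pf$ takes values below $1/3$ and above $2/3$. By connectedness, it takes values in $[1/3,2/3]$ at unboundedly many vertices, which contradicts the bound on $\|f-Pf\|_1$.

Apply Corollary~\ref{cor:sample}, keeping each edge of $G$ with probability $C/d$. With Lemma~\ref{lem:tutte}, this gives a subgraph $J\subseteq G$ that has a perfect matching $M$ and satisfies
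\begin{equation}\label{eq:J}
 \En/d\le\En_{\wh J}\le C\En/d .
\end{equation}
In particular $\Delta(J)\le C$. We fix $J$ and $M$, and call the edges of $M$ \emph{pairs}.

Whether an edge crosses a bipartition depends on both of its ends, whereas Lemma~\ref{lem:round} requires each term to depend on one variable. The next lemma lets us decide the two ends at different times.

\begin{lemma}\label{lem:batches}
For each positive integer $K\le d$, the pairs can be split into $K^2$ batches so that the graph $Y$ of edges with both ends in one batch satisfies $\En_{\wh Y}\le O(1/K)\En$.
\end{lemma}

\begin{proof}
Give each pair a first colour from $[K]$ so as to minimize the size of the set $Y_1$ of edges joining distinct pairs of equal colour. Each pair meets at most $2d/K$ edges of $Y_1$. We can therefore divide the pairs into at most $2d/K+1$ rounds with no edge of $Y_1$ inside a round.

In each round, every pair takes a uniformly random second colour from $[K]$. Consider its $Y_1$-edges to earlier pairs with the same second colour, and attach to it the sum of $(Pf(x)-Pf(y))^2$ over their lifts. This form has trace $O(1/d)$. Apply Lemma~\ref{lem:round} with $\epsilon=1$ in each round. The total of all these forms is at most
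\[
 2\En(Pf)/K+O(d/K)\,O(1/d)\,\En(f).
\]
Let the two colours determine the batch. The result follows from \eqref{eq:rough}, and from \eqref{eq:J} for the edges of $M$.
\end{proof}

\subsection{Balanced bipartitions}

For fixed $\theta>0$, call a spanning subgraph $H\subseteq G$ \emph{$\theta$-uniform} if, for all $v,S,f$,
\[
 \deg_H(v)=(\theta+o(1))d,\qquad
 \Phi_{\wh H}(S)=\theta\Phi_\Gamma(S)+o(|\partial S|),\qquad
 \En_{\wh H}(Pf)\le(\theta+o(1))\En(f).
\]
Call it \emph{faithful} if also $\En_{\wh H}=(\theta+o(1))\En$.

A \emph{signing} is a map $\sigma:V(G)\to\{\pm1\}$ that takes both values on every pair. It selects the set $X=\{v^{\sigma(v)}:v\in V(G)\}$ in $\Gamma$. Let $H^\sigma$ consist of the edges of $H$ whose ends have opposite signs. We identify it with $\wh H[X]$.

\begin{proposition}\label{prop:bip}
Given a bounded number of uniform subgraphs, there is a signing such that each of them, say a $\theta$-uniform graph $H$, has the following properties.
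\begin{enumerate}[label=\textup{(\roman*)}]
\item The graph $H-H^\sigma$ is $(\theta/2)$-uniform.
\item For every $S\subseteq V(\Gamma)$, we have $\sum_{x\in S\cap X}s(x)(\deg_{H^\sigma}(x)-\theta d/2)=o(|\partial S|)$.
\item If $H$ is faithful, then every $S\subseteq X$ equals $\tilde S\cap X$ for some $\tilde S\subseteq V(\Gamma)$ with $\theta|\partial\tilde S|\le C_0|\partial_{H^\sigma}S|$. Here $C_0$ is an absolute constant.
\end{enumerate}
\end{proposition}

\begin{proof}
We describe the constraints for one graph $H$. Those for the other graphs are imposed at the same time. Lemma~\ref{lem:round} is always used with $\epsilon=d^{-1/2}$.

First put each pair into a set $W$ with probability $1/20$, and write $\wh W=W^+\cup W^-$. By Lemma~\ref{lem:round}, we may assume that every vertex has $(\theta/20+o(1))d$ $H$-neighbours in $W$, and that
\[
 \sum_{x\in\wh W}\sum_{y\in N_{\wh H}(x)}(Pf(y)-Pf(x))^2\le(\theta/10+o(1))\En(f).
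\]
With \eqref{eq:smooth}, these facts give
\begin{equation}\label{eq:W}
 \sum_{x\in\wh W}\sum_{y\in N_{\wh H}(x)}(f(y)-Pf(x))^2\le(2\theta/5+o(1))\En(f)\le\theta\En(f)/2 .
\end{equation}

Apply Lemma~\ref{lem:batches} with $K\to\infty$ sufficiently slowly, so that $\En_{\wh Y}=o(\En)$ and $\Delta(Y)=o(d)$. Split each batch into its parts inside and outside $W$. We sign the resulting $2K^2$ \emph{stages} in turn, starting with those inside $W$. In each stage, every pair chooses one of its two signings uniformly, and Lemma~\ref{lem:round} fixes the outcome. The quantities to be controlled are listed below. Let $N^<(v)$ be the set of neighbours of $v$ in $H-Y$ that belong to earlier stages.

\smallskip\noindent\emph{Degrees.}
For each vertex we control the sum of the signs of its $(H-Y)$-neighbours in the current stage. The error is $O(\sqrt d)$. Thus every vertex has $(\theta/2+o(1))d$ $H$-neighbours of each sign, of which $(\theta/40+o(1))d$ lie in $W$. Also
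\begin{equation}\label{eq:earlier}
 \sum_{w\in N^<(v)}\sigma(w)=O(K^2\sqrt d).
\end{equation}

\smallskip\noindent\emph{Functionals.}
Write $f(v^\pm)=g(v)\pm h(v)$ and $Pf(v^\pm)=\bar g(v)\pm\bar h(v)$. Put
\[
 a_v=\sum_{w\in N^<(v)}\sigma(w)(h(v)+h(w)),\qquad
 b_v=(\deg_H(v)-\theta d)g(v)-\sum_{w\in N_H(v)}g(w).
\]
To a pair $uu'$ attach the functionals $\sigma(u)(a_u-a_{u'})$ and $\sigma(u)(b_u-b_{u'})$. Both have mean zero. Since $h(v)+h(w)=(h(v)-\bar h(v))+(h(w)+\bar h(v))$, the estimates \eqref{eq:smooth}, \eqref{eq:star}, and \eqref{eq:earlier} give $\|a_v\|_*=O(K^2)$. Next,
\[
 b_v=(\deg_H(v)-\theta d)(g(v)-\bar g(v))-\sum_{w\in N_H(v)}(g(w)-\bar g(v))-\theta d\,\bar g(v).
\]
The first two terms have norms $o(\sqrt d)$ and $O(1)$. Diffuseness gives $\|\bar g(u)-\bar g(u')\|_*=o(1/\sqrt d)$. Hence $\|b_u-b_{u'}\|_*=o(\sqrt d)$. As $K$ grows slowly, we obtain for every $f=\one_S$ that
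\begin{equation}\label{eq:linear}
 \sum_{vw\in H}\sigma(v)\sigma(w)(h(v)+h(w))=o(|\partial S|),\qquad
 \sum_v\sigma(v)b_v=o(|\partial S|).
\end{equation}
Here the edges of $Y$ contribute at most $|\partial_{\wh Y}S|$ to the first sum.

Every $F\subseteq G$ satisfies $\Phi_{\wh F}(S)=2\sum_{vw\in F}(h(v)+h(w))$. The first estimate in \eqref{eq:linear} therefore gives the second uniformity condition, with density $\theta/2$, for both $H^\sigma$ and $H-H^\sigma$. The sum in (ii) equals
\[
 \sum_v(\deg_{H^\sigma}(v)-\theta d/2)h(v)+\frac12\sum_v\sigma(v)b_v ,
\]
so (ii) follows.

\smallskip\noindent\emph{Forms.}
For each pair, consider the edges from its vertices $v$ to those $w\in N^<(v)$ with $\sigma(w)=\sigma(v)$. Attach to the pair the sum of $(Pf(x)-Pf(y))^2$ over their lifts. This form has trace $O(1/d)$, and each eligible edge occurs with probability $1/2$. This gives the third uniformity condition for $H-H^\sigma$ and proves (i).

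Once $W$ is signed, put $Z=\wh W\setminus X$. Let $P'f(x)$ be the mean of $f$ over the $\wh H$-neighbours of $x$ in $X\cap\wh W$. By \eqref{eq:star}, $\|P'f(x)-Pf(x)\|_*^2=O(1/d^2)$. Jensen's inequality gives $d\|f-P'f\|_2^2=O(\En(f))$, and so $\En(P'f)=O(\En(f))$.

Consider the form $\En_{(H-Y)^\sigma}(P'f)$. If the remaining signs are random, each edge of $\wh H-Z$ outside $\wh Y$ lies inside $X$ with probability at least $1/4$. In each later stage, the conditional expectation of this form is a fixed form plus one form of trace $O(1/d)$ for each current pair. We control these forms too. At the end,
\begin{equation}\label{eq:lower}
 \En_{H^\sigma}(P'f)\ge\tfrac14\En_{\wh H-Z}(P'f)-o(\En(f)).
\end{equation}

\smallskip\noindent\emph{Proof of (iii).}
Let $S\subseteq X$ and $b=|\partial_{H^\sigma}S|$. Among the functions equal to $\one_S$ on $X$, let $f$ minimize $\En$. Jensen's inequality gives
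\begin{equation}\label{eq:close}
 \sum_{x\in X}(f(x)-P'f(x))^2\le Cb/(\theta d).
\end{equation}
Hence $\En_{H^\sigma}(P'f)\le Cb$. Define $F$ to equal $\one_S$ on $X$, to equal $P'f$ outside $X\cup Z$, and to be harmonic for $\wh H$ on $Z$. By \eqref{eq:lower} and \eqref{eq:close},
\[
 \En_{\wh H-Z}(F)\le Cb+o(\En(f)).
\]
For $z\in Z$, the value $t=F(z)$ minimizes $\sum_{y\in N_{\wh H}(z)}(F(y)-t)^2$. Thus \eqref{eq:W} shows that the edges meeting $Z$ contribute at most $\theta\En(F)/2$ to $\En_{\wh H}(F)$. Since $H$ is faithful and $\En(f)\le\En(F)$, we conclude that $\En_{\wh H}(F)\le Cb$.

Put $\tilde S=\{F\ge1/2\}$. Every vertex has at least $\theta d/3$ $\wh H$-neighbours in $X$, where $F$ takes the values $0$ and $1$. Therefore $\|F-\one_{\tilde S}\|_2^2\le C\En_{\wh H}(F)/(\theta d)$. It follows that $\En_{\wh H}(\one_{\tilde S})\le Cb$, and faithfulness gives (iii).
\end{proof}

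\subsection{Absorbing a sparse remainder}

\begin{proposition}\label{prop:absorb}
There is $\theta_0>0$ such that the following holds for every fixed $0<\theta\le\theta_0$ and every sufficiently small $\beta>0$. Let $\sigma$ be a signing, and let $B\subseteq G^\sigma$ and $L\subseteq G$ be edge-disjoint regular spanning subgraphs. Suppose that
\begin{enumerate}[label=\textup{(\roman*)},nosep]
\item every $S\subseteq X$ equals $\tilde S\cap X$ for some $\tilde S$ with $|\partial\tilde S|\le2C_0|\partial_BS|$;
\item $\En_{\wh L}\le12\theta\En$, and $L-L^\sigma$ has minimum degree at least $\theta d/2$;
\item $|\partial_{L^\sigma}U|\le\beta|\partial_GU|$ for all $U\subseteq V(G)$.
\end{enumerate}
Then $B\cup L$ has a $1$-factorization.
\end{proposition}

\begin{proof}
Let $\alpha$ be a small absolute constant and put $\theta_0=\alpha^2$. Implied constants below do not depend on $\alpha$ or $\theta$. Each edge of $I:=L-L^\sigma$ is positive or negative, according to the sign of its ends. By (ii), $\Delta(L)\le12\theta d$.

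\smallskip\noindent\emph{Forming units.}
Let $U$ be a union of pairs. Since $L$ is regular,
\[
 \Bigl|\sum_{v\in U}\sigma(v)\deg_I(v)\Bigr|
 =\Bigl|\sum_{v\in U}\sigma(v)\deg_{L^\sigma}(v)\Bigr|
 \le\beta|\partial_GU|\le\beta d|\partial_JU| .
\]
So the surplus of positive over negative edge-ends at the pairs can be routed by an integral flow in $J/M$, with at most $\lceil\beta d\rceil$ on each edge. For small $\beta$, less than $\theta d/2$ flow enters or leaves any pair. For each unit of flow along an edge, match a positive end at its tail to a negative end at its head. Match the remaining ends within their pairs.

This defines a $2$-regular bipartite multigraph between the positive and the negative edges. A perfect matching of it partitions $I$ into \emph{units} $\{aa',bb'\}$, where $aa'$ is positive, $bb'$ is negative, and $J$ has an $a$--$b$ walk of length at most three.

Split the four vertices of a unit into two \emph{dipoles}. Use $a^+b^-$ and $a'^+b'^-$ if the walk is odd, and $a^+b'^-$ and $a'^+b^-$ if it is even. Each dipole is joined in $\Gamma$ by a walk of length at most five, made of lifts of the unit and of its $J$-walk. Each edge of $J$ is used $O(\theta d)$ times. By (ii) and \eqref{eq:J}, the multigraph $D$ of all dipoles satisfies $\En_D=O(\theta)\En$. By diffuseness, each dipole $xy$ has $\|Pf(x)-Pf(y)\|_*^2=o(1/d)$.

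\smallskip\noindent\emph{Forming matchings.}
Assign each unit uniformly to one of $\lfloor\alpha d\rfloor$ groups. Lemma~\ref{lem:round} gives an assignment in which every group, with vertex multiset $Z\subseteq X$, has the following properties. All multiplicities in $Z$ are $O(1)$, every vertex of $\Gamma$ has $O(\alpha d)$ neighbours in $Z$, and
\begin{align}
 \sum_{z\in Z}\sum_{y\sim z}(Pf(y)-Pf(z))^2&=O(\alpha)\En(f),\notag\\
 \sum_{\text{dipoles }xy}(Pf(x)-Pf(y))^2&=O(\alpha/d)\En(f).\label{eq:dipoles}
\end{align}
Indeed, the expectations obey these bounds because $\theta\le\alpha^2$, and the two kinds of forms have traces $O(1/d)$ and $o(1/d)$. Put $w_z=\sum_{y\sim z}(f(y)-Pf(z))^2$. By \eqref{eq:smooth},
\begin{equation}\label{eq:wz}
 \sum_{z\in Z}w_z=O(\alpha)\En(f).
\end{equation}
Split each group greedily into $O(1)$ groups of vertex-disjoint units. This partitions $I$ into $N=O(\alpha d)$ matchings $I_i$. Their vertex sets $Z_i$ have $s(Z_i)=0$, and \eqref{eq:dipoles} and \eqref{eq:wz} remain true.

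\smallskip\noindent\emph{Completing the matchings.}
Give each edge of $B$ a uniform label from $[N]$. Let $B_i$ consist of the edges of $B-Z_i$ with label $i$, and fix the labels by Corollary~\ref{cor:sample} with $\epsilon=1/10$. We claim that $B_i$ has a perfect matching on $X\setminus Z_i$.

Otherwise, Hall's theorem gives $S_0\subseteq X\setminus Z_i$ with $s(S_0)>0$ and $\partial^+_{B_i}S_0=\emptyset$. Add vertices of $Z_i$ to $S_0$ to form a set $S$ with $b:=|\partial_BS|$ as small as possible. Take $\tilde S$ from (i) and put $f=\one_{\tilde S}$. Then $0<\En(f)\le2C_0b$.

Let $k$ be the degree of $B$. By minimality, each $z\in Z_i$ has at least $k/2$ $B$-neighbours on its own side of the cut. Hence $(f(z)-Pf(z))^2\le2w_z/k$, and at most $2w_z$ edges of $\partial_BS$ meet $z$. By \eqref{eq:dipoles} and \eqref{eq:wz}, only $O(\alpha b)$ edges of $\partial_BS$ meet $Z_i$, and
\[
 |s(S\cap Z_i)|\le\sum_{\text{dipoles }xy}(f(x)-f(y))^2=O(\alpha b/k).
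\]
Now $|\partial_B^+S|=(b+k\,s(S))/2$. For small $\alpha$, at least $b/3$ of these edges avoid $Z_i$. Corollary~\ref{cor:sample} gives
\[
 |\partial^+_{B_i}S_0|\ge\frac{b}{3N}-\frac{b}{10N}-O(b/d)>0,
\]
a contradiction.

Thus the $I_i$ extend to edge-disjoint perfect matchings of $B\cup L$. What remains is regular and bipartite, so K\H onig's theorem finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:diffuse}]
Choose $T\ge1$ with $\theta:=2^{-T}\le\theta_0$. Take $\beta\le\theta$ from Proposition~\ref{prop:absorb}, and put $\beta'=\beta/(2T)$. Corollary~\ref{cor:sample} splits $G$ into faithful uniform graphs $H_1,R_1,\dots,R_T$, where each $R_i$ has density $\beta'$ and $H_1$ has density $\theta_1=1-\beta/2$.

For $i=1,\dots,T$, apply Proposition~\ref{prop:bip} to $H_i$ and $R_i$, obtaining $\sigma_i$. Put $H_{i+1}=H_i-H_i^{\sigma_i}$ and $\theta_{i+1}=\theta_i/2$. Choose $\lambda\in[1/4,3/4]$ so that $k_i=(\theta_i+\lambda\beta')d/2$ is an integer. Property (ii) for both graphs and property (iii) for $R_i$ verify the hypothesis of Lemma~\ref{lem:ore} for $R_i^{\sigma_i}$, with $b=k_i-\deg_{H_i^{\sigma_i}}$. Hence edges of $R_i^{\sigma_i}$ complete $H_i^{\sigma_i}$ to a $k_i$-regular bipartite graph $B_i$.

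The graph $L=G-(B_1\cup\dots\cup B_T)$ is regular. It consists of $H_{T+1}$ and some edges of the $R_i$. By \eqref{eq:rough}, $\En_{\wh L}\le(10\theta+\beta)\En$. Every edge of $H_{T+1}$ has ends of equal sign under $\sigma_1$. Therefore Proposition~\ref{prop:absorb} applies to $\sigma_1$, $B_1$, and $L$. K\H onig's theorem factorizes $B_2,\dots,B_T$.
\end{proof}

\section{Dense blocks and their quotients}\label{sec:blocks}

\subsection{The block structure}

We find the blocks by spectral embedding, as used for example in~\cite{LO}. A related decomposition of dense vertex-transitive graphs appears in~\cite{CHM}.

\begin{lemma}\label{lem:cluster}
Let $\Gamma$ be a connected $d$-regular vertex-transitive graph on $n$ vertices. Fix $\kappa>0$ and let $\delta=o(1)$. Suppose that $P$ has $k\ge\max\{2,\kappa n/d\}$ eigenvalues in $[1-\delta,1]$. Then deleting an $\Aut(\Gamma)$-invariant edge set of degree $O(\delta d)$ disconnects $\Gamma$ into components of order $O(d)$.
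\end{lemma}

\begin{proof}
Project $\one_x$ onto the span of these eigenvectors, and normalize it to a unit vector $\psi(x)$. By transitivity,
\[
 \sum_y\langle\psi(x),\psi(y)\rangle^2=n/k,\qquad
 \sum_{y\sim x}\|\psi(x)-\psi(y)\|_2^2\le2\delta d .
\]
Put $t=\lceil20/\kappa\rceil$, and delete the edges $xy$ with $\|\psi(x)-\psi(y)\|_2>1/(2t)$. Each vertex loses $O(\delta d)$ edges. In what remains, every vertex $y$ within distance $t$ of $x$ has $\langle\psi(x),\psi(y)\rangle\ge7/8$. This ball therefore has at most
\[
 4n/(3k)\le\min\{2n/3,\ 4d/(3\kappa)\}
\]
vertices. It is a whole component. Otherwise, a geodesic from $x$ would give $t/3$ disjoint neighbourhoods inside it, each of size at least $d/2$.
\end{proof}

For a connected graph $H$, let $H^\sharp$ be $H$ if $H$ is bipartite and $\wh H$ otherwise.

\begin{proposition}\label{prop:structure}
Let $G$ be connected, nonbipartite, and vertex-transitive, and suppose that no subsequence of the graphs $\wh G$ is diffuse. After passing to a subsequence, $E(G)$ splits into invariant sets of \emph{core}, \emph{heavy}, and \emph{light} edges with the following properties.
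\begin{enumerate}[label=\textup{(\roman*)}]
\item Each component $H$ of the core edges, called a \emph{piece}, has degree $d-o(d)$, and $H^\sharp$ has a gap. A \emph{cell} is a nonbipartite piece or one side of a bipartite piece.
\item The components of the core and heavy edges together, called \emph{blocks}, have order $m=O(d)$.
\item If two cells, possibly equal, are joined by a heavy edge, then they are joined by $\omega(d)$ heavy edges. Each vertex meets a fraction $O(1/d)$ of these.
\item The light edges form a graph $F$ of bounded degree.
\end{enumerate}
\end{proposition}

\begin{proof}
Put $\Gamma=\wh G$ and $n=|V(\Gamma)|$. Some edge has $r(e)\ge\eta/d$, where $\eta>0$ is fixed. Let its orbit $O$ have degree $a$. Take an $\En$-orthonormal eigenbasis $(\varphi_\lambda)$ of $P$ modulo constants. Then
\[
 \frac{an}{2}\cdot\frac\eta d\le\sum_{e\in O}r(e)=\sum_\lambda\lambda^2\En_O(\varphi_\lambda)
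 \le a\sum_\lambda\lambda^2\min\Bigl\{1,\frac{2}{d(1-\lambda)}\Bigr\}.
\]
Since $\sum\lambda^2\le n/d$, at least $\eta n/(4d)$ eigenvalues lie in $[1-8/(\eta d),1)$. Apply Lemma~\ref{lem:cluster}. The deleted set is invariant under exchanging the two sides, so it is the lift of an invariant set of bounded degree in $G$. Declare these edges light. The remaining components have order $O(d)$.

Suppose that the current components $H$ have a subsequence along which the second eigenvalue of $H^\sharp$ tends to $1$. Pass to it and apply Lemma~\ref{lem:cluster} to every $H^\sharp$. This deletes $o(d)$ edges at each vertex and at least halves $|V(H^\sharp)|$. The process stops after boundedly many steps and leaves the pieces.

A component from the first step contains $O(1)$ cells. After passing to a subsequence, the number of later deleted edges between two of its cells is either $O(d)$ or $\omega(d)$. Declare these edges light in the first case and heavy in the second. Each cell has $O(d)$ light edge-ends, so transitivity gives (iv).

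Finally, the stabilizer of a cell is transitive on that cell. The subgroup that also fixes a given cell of the same block has bounded index, so its orbits on the first cell have size $\Omega(d)$. This proves the last assertion of (iii).
\end{proof}

Let $H$ be a piece or a block, in both cases without its light edges. A set $T\subseteq V(H)$ is \emph{admissible} if $|T|\equiv|V(H)|\pmod2$ and, when $H$ is bipartite, $T$ meets its two sides equally. Given a colouring of $F$ and a block, let $T_c$ be the set of vertices of that block incident with colour $c$.

\begin{definition}
A proper edge-colouring of $F$ with colours $1,\dots,d$ is \emph{good} if every block satisfies the following conditions. All sets $T_c$ are admissible. They have size $o(d)$, except that one colour may be a perfect matching of $G$. At least $d/25$ of them have size at most one.
\end{definition}

\subsection{Completion inside the blocks}

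\begin{lemma}\label{lem:piece}
Let $H$ be a connected $(d-q)$-regular graph of order $O(d)$, where $q=o(d)$ and $H^\sharp$ has a gap. Let $T_1,\dots,T_d$ be admissible sets of size $o(d)$ that cover every vertex exactly $q$ times. Suppose that $\Omega(d)$ of them have size at most one and are pairwise disjoint. Then $E(H)$ splits into matchings $N_1,\dots,N_d$ with $V(N_c)=V(H)\setminus T_c$.
\end{lemma}

\begin{proof}
Set aside $r=\Theta(d)$ of the colours with small disjoint sets, where $r\le d/2$. If $H$ is bipartite, split it into perfect matchings. Otherwise, use Vizing's theorem to split it into $d-q+1$ matchings whose sizes differ by at most one. Each matching misses $O(1)$ vertices, and each vertex is missed at most once.

Put each matching into a reserve graph $R$ independently with probability $r/d$. The adjacency matrices satisfy $\E\tr(A_R-(r/d)A_H)^4=O(d^3)$. After moving $o(d)$ matchings, we may therefore assume that exactly $d-r$ remain outside $R$ and that
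\[
 \|A_R-(r/d)A_H\|=o(d).
\]
Assign the remaining matchings to the other colours by a random bijection, and delete from $N_c$ its edges meeting $T_c$. Each vertex loses $O(q)$ edges in expectation. By Azuma's inequality, we may assume that every vertex loses $o(d)$.

We now enlarge each $N_c$ along augmenting paths of bounded length whose new edges come from $R$. In total $o(d^2)$ paths are needed. We forbid as interior vertices those that have already been used more than a suitable $o(d)$ times. Only $o(d)$ vertices are ever forbidden, and all changed edges form a graph of maximum degree $o(d)$.

To find a path, take two uncovered vertices $u,v\notin T_c$, on opposite sides if $H$ is bipartite. Admissibility makes this possible until $N_c$ is complete. Extend $N_c$ to an involution $\Pi$ of $V(H)$, which exchanges the sides in the bipartite case. Put $W=A_R/r$. Its columns have sum $1+o(1)$ and norm $O(d^{-1/2})$. The gap therefore gives, for a large constant $t$,
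\[
 \one_u^TW(\Pi W)^t\one_v\ge\frac{1}{2|V(H)|}.
\]
So there are $\Omega(d^t)$ sequences $u,x_1,\Pi x_1,\dots,x_t,\Pi x_t,v$ whose first, third, and later odd-numbered steps are edges of $R$. Only $o(d^t)$ of them repeat a vertex, have a forbidden or uncovered interior vertex, or use a reserve edge that was used before. Any other sequence is the required path.

The unused edges form a graph $R'$ that differs from $R$ in maximum degree $o(d)$. Its degrees are $r-1$ on the sets that were set aside, and $r$ elsewhere. If $|V(H)|$ is even, these sets are empty. Otherwise they are $r$ distinct singletons, and we join a new vertex to them. In both cases we have an $r$-regular graph of even order. Either it is bipartite, or its double cover has a gap, because the adjacency matrix has changed by $o(d)$ in norm. K\H onig's theorem or Theorem~\ref{thm:diffuse} supplies the last $r$ matchings.
\end{proof}

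\begin{proposition}\label{prop:lift}
Every good colouring of $F$ extends to a $1$-factorization of $G$.
\end{proposition}

\begin{proof}
We work in one block and discard the perfect-matching colour, if there is one. We first give each colour $c$ a set of $O(|T_c|+1)$ heavy edges, so that the enlarged set $T_c$ is admissible in every piece. For now we only choose how many edges join each two cells.

If the pieces are nonbipartite, use a subgraph of a spanning tree on the pieces. If they are bipartite, allow negative multiplicities at first. Move all imbalances along a spanning tree to a single piece. The resulting imbalance is zero if the block is bipartite. Otherwise it is even, and an odd closed walk in the block lets us change it by $\pm2$. The heavy edges form a regular graph, so there is a positive choice of multiplicities with no imbalance. Since there are $O(1)$ cells, there is also a bounded positive integral choice. Adding a multiple of it removes the negative multiplicities.

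For colours with $|T_c|\le1$ we choose more carefully. If the pieces are even, we add nothing. If they are odd, the graph of heavy adjacencies between pieces is connected and vertex-transitive. We take a matching in it that covers exactly the pieces disjoint from $T_c$. These colours then meet each piece in at most one vertex.

Only $O(d)$ heavy edges have been requested. By Proposition~\ref{prop:structure}(iii), we can choose them greedily so that they form a graph of bounded degree and the colouring stays proper.

Counting edge-ends shows that the uncoloured heavy edges have an even number of ends in each piece, and equally many on both sides of a bipartite piece. There are $O(1)$ cells, so these edges split into sets of bounded size with the same property. Call these sets \emph{circuits}.

We may assume that every circuit is a matching. Indeed, suppose that $e$ meets another edge of its circuit. Exchange it with an uncoloured heavy edge $e'$ between the same cells, chosen so that $e'$ avoids the circuit of $e$, and the circuit of $e'$ avoids $e$. These conditions exclude a fraction $O(1/d)$ and a further $o(d)$ of the $\omega(d)$ candidates. The exchange reduces the number of conflicts.

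Now assign the circuits one at a time to the first $\lfloor d/100\rfloor$ colours. Always take the least used colour that keeps the colouring proper. Only $o(d)$ colours are unavailable at each step, and there are $o(d^2)$ circuits. Thus all sets $T_c$ still have size $o(d)$.

In each piece, $\Omega(d)$ colours still meet at most one vertex. Their edges form a graph of bounded degree, so $\Omega(d)$ of the corresponding sets are disjoint. Lemma~\ref{lem:piece} colours the core edges.
\end{proof}

\subsection{Colouring the quotient}

We use two observations. First, contract the parts of an invariant partition into sets of size $\Theta(d)$, and keep an invariant set of light edges. In the double cover $\wh Q$ of the resulting multigraph, each edge orbit has $\Omega(d|V(Q)|)$ edges. All resistances in $\wh Q$ are therefore $O(1/d)$, and Corollary~\ref{cor:sample} applies.

Second, for large $N$ there is a local rule that gives each edge of $F$ a uniformly distributed label in $\mathbb Z_N$, such that edges sharing a vertex have labels that are neither equal nor consecutive. To obtain it, split $F$ into $O(1)$ matchings and treat them in turn, letting each edge choose uniformly among its permitted labels. The marginals are uniform by cyclic symmetry. We call this the \emph{separated labelling}. The union of two consecutive label classes is a matching of $G$.

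\begin{proposition}\label{prop:even}
If $m$ is even, then $F$ has a good colouring.
\end{proposition}

\begin{proof}
We may assume that $F$ has an edge. Form $Q$ from $F$ by contracting each block, or each side of a block if the blocks are bipartite, and keep the loops. Then $Q$ is $\Delta$-regular with $\Delta=\Theta(d)$.

Take the separated labelling with $N=\lfloor d^{1/3}\rfloor$, and let each edge also choose one of its two lifts uniformly. Let $F_i\subseteq\wh Q$ consist of the chosen lifts with label $i$. By Corollary~\ref{cor:sample}, we may assume that
\[
 |\partial_{F_i}S|\ge\frac{|\partial_{\wh Q}S|}{5N},\qquad
 \Phi_{F_i}(S)=\frac{\Delta}{2N}s(S)+O\bigl(|\partial_{\wh Q}S|/d\bigr).
\]
For each $j\le N$, choose $\lambda\in[1/4,3/4]$ so that $k_j=(j-1+\lambda)\Delta/(2N)$ is an integer. Since $N/d=o(1/N)$, Lemma~\ref{lem:ore} completes $F_1\cup\dots\cup F_{j-1}$ by edges of $F_j$ to a $k_j$-regular graph. Its projection $Q_j\subseteq Q$ is $2k_j$-regular.

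Put $Q_0=\emptyset$ and $Q_{N+1}=Q$, and give colour $j$ to $Q_j\setminus Q_{j-1}$. This set uses only the labels $j-1$ and $j$, so it is a matching of $G$. It is regular in $Q$, of degree $O(d/N)$. This gives admissibility for bipartite blocks. For nonbipartite blocks the degree is even, because $\Delta$ is a multiple of $m$. All other colours are unused.
\end{proof}

For odd blocks, every colour must leave every block. This is where the bound $2d-2$ of Lemma~\ref{lem:clz} enters.

\begin{proposition}\label{prop:odd}
Suppose that $G$ has even order, that $m$ is odd, and that $|\partial_GA|\ge2d-2$ whenever $2\le|A|\le|V(G)|-2$. Then $F$ has a good colouring.
\end{proposition}

\begin{proof}
Contract the blocks and delete loops to form $Q$. Let each vertex of $G$ have $q$ edges leaving its block. Then $Q$ is vertex-transitive, has even order, and has degree $\Delta=qm$. Its edge-connectivity is $\lambda\ge2d-2$. Also $m\ge d-O(1)$.

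\smallskip\noindent\emph{Frames.}
A \emph{frame} is a sequence $Y_1,\dots,Y_{d-1}$ of edge-disjoint subgraphs of $Q$ with the following properties.
\begin{itemize}[nosep]
\item Each $Y_j$ is a perfect matching or a bounded-degree spanning tree of $Q$, and is a matching of $G$.
\item For $j>0.9d$, each $Y_j$ is a tree, and two consecutive such trees together form a matching of $G$.
\item The union of the $Y_j$ has maximum degree at most $2.6d$ in $Q$.
\end{itemize}

A frame gives a good colouring as follows. For $j\le0.9d$, give colour $j$ to a subgraph of $Y_j$ with all degrees odd. At each block, at least $(3\lfloor0.9d\rfloor-2.6d)/2\ge d/25$ of these colours have degree one.

Next consider the uncoloured edges of $F$ outside the trees $Y_j$ with $j>0.9d$. Colour them greedily and properly with colours above $0.9d$, so that each colour has $O(1)$ ends in each block. An edge that meets such a tree $Y_j$ in $G$ must also avoid the colours $j$ and $j+1$. This is possible because $F$ has bounded degree and $m=O(d)$.

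Finally, for $j>0.9d$ in increasing order, divide $Y_j$ between colours $j$ and $j+1$ so that colour $j$ becomes odd at every block. Each block is regular of even degree, so its number of light edge-ends is congruent to $d$ modulo $2$. Hence colour $d$ is odd at every block as well.

\smallskip\noindent\emph{Reduction to three cases.}
We claim that one of the following holds.
\begin{enumerate}[label=\textup{(\alph*)},nosep]
\item After deleting at most one perfect matching of $G$, every component of $Q$ consists of two blocks, joined by a regular bipartite graph with at least $d-1$ edges.
\item We have $\lambda\ge2.4d$.
\item We have $\Delta<2.4d$, and $|\partial_QA|\ge1.1\Delta$ whenever $2\le|A|\le|V(Q)|-2$.
\end{enumerate}
We may assume that $|V(Q)|\ge4$ and $\lambda<2.4d$. By submodularity, a smallest side of a minimum cut of $Q$ is a block of imprimitivity. Suppose that it consists of $t$ blocks. Its vertices in $G$ all have the same number $q'$ of edges leaving it, so $\lambda=tq'm$ and $tq'\le2$. If $t=2$, the edges leaving its translates form a perfect matching of $G$. Also $q\ge2$ and $m\ge d-1$, so (a) holds. Otherwise $\lambda=\Delta$ and $q\le2$.

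Suppose that (c) fails. Among the sets with $2\le|A|\le|V(Q)|-2$, choose one with smallest boundary, and then of smallest size. If $|A|\ge3$, the uncrossing argument of~\cite[Lemma~2.7]{CLZ} shows that $A$ is a block of imprimitivity. Indeed, a different translate $A'$ meeting $A$ would give the smaller minimizer $A\setminus A'$ if this set has at least two elements, and $A\cap A'$ otherwise. But then $|\partial_QA|\ge3m>1.1\Delta$.

So $A$ consists of two blocks $B,B'$ joined by more than $0.45\Delta$ edges. In the stabilizer of $B$, the subgroup fixing $B'$ has index at most two. Since $|B|$ is odd, this subgroup is still transitive on $B$. The same holds with $B$ and $B'$ exchanged, so the graph between them is regular. As $|V(Q)|\ge4$, it is a perfect matching and $q=2$. Pairs of blocks joined in this way form either a perfect matching of $Q$ or a cycle through all of $V(Q)$. In both cases they contain a perfect matching of $Q$. The edges of $Q$ outside the matched pairs form a perfect matching of $G$, and $m\ge d-1$. Thus (a) holds.

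\smallskip\noindent\emph{Case (a).}
Give the deleted matching, if any, its own colour. In each component, a single edge is a spanning tree. The edges between the two blocks can be listed so that consecutive ones are disjoint in $G$. The frame argument therefore applies to each component, with the remaining colours.

\smallskip\noindent\emph{Packing trees.}
Fix $\gamma,\epsilon>0$. Let $w:E(Q)\to[0,1]$ have weighted degrees at most $2.5d$ and satisfy $w(\partial_QA)\ge\gamma|\partial_QA|$ for all $A$. Suppose that every partition of $V(Q)$ into $t$ parts has crossing weight at least $k(t-1)$, where $k\ge d/2$.

Take the separated labelling with $N=\lfloor d/K\rfloor$, and keep each edge $e$ with probability $w(e)$. If the constant $K$ is large, Corollary~\ref{cor:sample} gives an outcome in which every label class has $(1\pm\epsilon)w(\partial_QA)/N$ edges in each cut $\partial_QA$. Each class then contains $\lfloor(1-\epsilon)k/N\rfloor$ edge-disjoint spanning trees. List them class by class. For small $\epsilon$, we obtain at least $(1-2\epsilon)k$ trees in the support of $w$ that satisfy the degree and matching conditions of a frame.

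\smallskip\noindent\emph{Case (b).}
The multigraph $Q$ has $k=\lfloor1.2d\rfloor$ edge-disjoint spanning trees. Average the indicator of their union over $\Aut(G)$. The result $w_0$ has weighted degrees at most $2k$. For small $\gamma$, the weighting $w=\max\{w_0,\gamma\}$ meets the conditions above and gives a frame.

\smallskip\noindent\emph{Case (c).}
Split $Q$ into $N=\lfloor d/K\rfloor$ classes by Corollary~\ref{cor:sample}. If the constant $K$ is large, each class satisfies \eqref{eq:tutte} with $p=1/N$. By Lemma~\ref{lem:tutte}, we can take a perfect matching of $Q$ from each of $a=\lfloor N/20\rfloor$ classes.

These matchings use at most a fraction $0.051$ of any cut. By (c), the remainder is $(\Delta-a)$-edge-connected. Let $w$ be its indicator, and put
\[
 k=(\Delta-a)/2\ge d-1-a/2 .
\]
Since $a=\Omega(d)$, a sufficiently small $\epsilon$ gives at least $d-1-a$ trees. The $a$ matchings followed by these trees form a frame, because $\Delta<2.4d$.
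\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Suppose that there is a sequence of counterexamples with $d\to\infty$. By K\H onig's theorem, they are nonbipartite.

Suppose that $G$ has a cut as in Lemma~\ref{lem:clz}. The resulting block $B$ has even order, since $G$ is a counterexample. Each translate of $B$ induces a regular graph of degree greater than $|B|/2$, which has a $1$-factorization by~\cite{CKLOT}. The other edges form a perfect matching, a contradiction. Hence $|\partial_GA|\ge2d-2$ whenever $2\le|A|\le|V(G)|-2$.

By Theorem~\ref{thm:diffuse}, no subsequence of the double covers is diffuse. Apply Proposition~\ref{prop:structure}. According to the parity of $m$, Proposition~\ref{prop:even} or Proposition~\ref{prop:odd} gives a good colouring of the light edges. Proposition~\ref{prop:lift} extends it to a $1$-factorization, a contradiction.
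\end{proof}

\section{Concluding remarks}\label{sec:remarks}

\subsection{The exceptional case occurs}

Let $X$ be a connected cubic arc-transitive graph, and let $\ell X$ be obtained by giving every edge multiplicity $\ell$. Replace each vertex by a clique on its $3\ell$ edge-ends. The resulting graph $K(\ell X)$ is vertex-transitive of degree $3\ell$. Bryant and Dean~\cite{BD} used it to find vertex-transitive graphs without Hamilton decompositions. The following parity argument goes back to Meredith~\cite{Mer}.

\begin{proposition}\label{prop:example}
If $X$ is the Petersen graph and $\ell$ is odd, then $K(\ell X)$ has even order and no $1$-factorization.
\end{proposition}

\begin{proof}
The order is $30\ell$. Each clique is odd and has exactly $3\ell$ outgoing edges. Every factor of a $1$-factorization would use exactly one of them, so contraction would give a $1$-factorization of $\ell X$. A perfect matching of the Petersen graph contains zero or two edges of a fixed $5$-cycle. In $\ell X$ this cycle carries $5\ell$ edges, an odd number.
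\end{proof}

\subsection{Further questions}

If some group acts regularly on the arcs of $X$, then $K(\ell X)$ is a Cayley graph~\cite{BD}. The remaining large-degree case of Conjecture~\ref{conj:stong} therefore includes the problem of $1$-factorizing $\ell X$ for all such cubic graphs $X$ and all large odd $\ell$.

The examples in Proposition~\ref{prop:example} have $|B|=d$, whereas Theorem~\ref{thm:main} leaves open the range $d\le|B|\le2d-3$.

\begin{problem}
Does Theorem~\ref{thm:main} remain true if only blocks of size exactly $d$ are excepted?
\end{problem}

\begin{problem}
Does every connected vertex-transitive graph of even order and even degree have a $1$-factorization?
\end{problem}

\end{document}
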